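\documentclass[12pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}

\title{Baker type lower bounds with factorial weights\\ and greatest common divisors of factorial sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\bE$ be the ring of values at rational points of $E$-functions with rational coefficients. We prove a subspace theorem which involves all primes at once. Its real linear forms have coefficients in $\bE$. Its $p$-adic linear forms have values of Euler type series as coefficients, and are measured by the largest factorial dividing them. It follows that Baker's lower bound for linear forms in exponential values survives when each coefficient is stripped of its factorial part. We also obtain an analogue of the gcd theorems of Bugeaud, Corvaja, Zannier and Levin for sequences of factorial growth. For instance, any two of $n!$, $n!+1$, the derangement number $D_n$ and the sum $0!+\dots+(n-1)!$ have greatest common divisor at most $n!^{\epsilon}$ for all large $n$.
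\end{abstract}

\section{Introduction}

Let $\xi_0,\dots,\xi_m$ be values at rational points of $E$-functions with rational coefficients, and suppose that they are linearly independent over $\Q$. The basic case is $\xi_j=e^{\alpha_j}$ with distinct rational $\alpha_j$. For a non-zero integer $\beta$ put
\[
\beta^*=|\beta|/k!,\quad\text{where $k!$ is the largest factorial dividing }\beta,
\]
and put $0^*=1$. One of our results is the lower bound
\begin{equation}\label{BAKER}
|\beta_0\xi_0+\dots+\beta_m\xi_m|\ge\frac{c\,H^{1-\epsilon}}{\beta_0^*\cdots\beta_m^*},\qquad H=\max_j|\beta_j|,
\end{equation}
for all $(\beta_0,\dots,\beta_m)\in\Z^{m+1}\setminus\{0\}$. Here $\epsilon>0$ is arbitrary, and $c>0$ depends only on $\epsilon$ and the $\xi_j$.

For exponential values, and with $\max\{1,|\beta_j|\}$ in place of $\beta_j^*$, this is due to Baker \cite{Ba}, who could take $\epsilon$ of order $1/\sqrt{\log\log H}$. Explicit versions were given by Mahler \cite{Ma} and by Ernvall-Hyt\"onen, Lepp\"al\"a and Matala-aho \cite{ELM}. The paper \cite{ELM} is our starting point.

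For algebraic $\xi_j$, the counterpart of Baker's inequality follows from Schmidt's subspace theorem \cite{Schm}. Many arithmetic applications of that theorem need Schlickewei's extension \cite{Schl}, which takes divisibility into account. A well-known one is the bound $\gcd(2^n-1,3^n-1)\le e^{\epsilon n}$, for large $n$, of Bugeaud, Corvaja and Zannier \cite{BCZ}. We prove an extension of this kind for $E$-functions, Theorem \ref{SUB}, in which factorials take over the role of $S$-units. We then deduce a gcd theorem, Theorem \ref{GCD}.

As in \cite{Ba,Ma,ELM}, the approximations come from Siegel's lemma. We impose vanishing conditions both at $z=0$ and at $z=\infty$. The former give small real values, and the latter give divisibility by factorials. The outcome is Theorem \ref{BOX}, a form of Dirichlet's box principle in which the solutions span a subspace independent of the parameter. Both main theorems are derived from it.

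\section{Results and comparison}

\subsection{Results}

A series is \emph{holonomic} if it satisfies a non-zero linear differential equation over $\Q(z)$. Put $d_0=1$ and $d_k=\lcm(1,\dots,k)\le3^k$.

Let $\cE$ be the ring of $E$-functions with rational coefficients. These are the holonomic series $\sum_{k\ge0}a_kz^k/k!\in\Q[[z]]$ such that, for some $C$, both $|a_k|$ and the least common denominator of $a_0,\dots,a_k$ are at most $C^{k+1}$.

Let $\cF$ be the set of holonomic series $\varphi=\sum_{k\ge0}c_kz^{-k}\in\Z[[1/z]]$ such that, for some positive integer $C$,
\begin{equation}\label{FDEF}
|c_k|\le C^{k+1}k!,\qquad k!\mid d_k^{\,C}c_l\qquad(l\ge k\ge0).
\end{equation}
This is also a ring (Section \ref{PRE}). The sum $\varphi(1)=\sum c_k$ converges in every $\Z_p$, and so in $\Zh=\prod_p\Z_p$. Write
\[
\bE=\{f(1):f\in\cE\}\subset\R,\qquad \bF=\{\varphi(1):\varphi\in\cF\}\subset\Zh .
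\]
The ring $\bE$ contains $\Q$ and the numbers $e^\alpha$, $\sin\alpha$, $J_0(\alpha)$ for $\alpha\in\Q$. The ring $\bF$ contains $\Z$ and Euler's sums $\sum k!\,t^k$ for $t\in\Z$.

For $\eta\in\Zh$ define
\[
|\eta|_!=\inf\{1/k!:\ \eta\in k!\,\Zh\},
\]
so that $\beta^*=|\beta|\,|\beta|_!$ for a non-zero integer $\beta$. Let $\gcd(\eta,q)$ be the largest divisor of the positive integer $q$ which divides $\eta$. We call $\eta$ \emph{non-degenerate} if $\gcd(\eta,n!)=n!^{o(1)}$ as $n\to\infty$. Every non-zero integer is non-degenerate, and Lemma \ref{ND} gives further examples. The maximum norm of a vector $x$ is denoted by $|x|$.

\begin{Theorem}\label{SUB}
Let $r\ge2$. Let $L_1,\dots,L_r$ be linear forms in $r$ variables with coefficients in $\bE$ and non-zero determinant. Let $M_1,\dots,M_r$ be linear forms in $r$ variables with coefficients in $\bF$ and non-degenerate determinant. Then, for every $\epsilon>0$, the solutions $x\in\Z^r\setminus\{0\}$ of
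\begin{equation}\label{SUBINEQ}
\prod_{i=1}^r|L_i(x)|\,|M_i(x)|_!\le|x|^{-\epsilon}
\end{equation}
lie in finitely many proper subspaces of $\Q^r$.
\end{Theorem}

\begin{Corollary}\label{COR}
The bound \eqref{BAKER} holds for all $\xi_0,\dots,\xi_m\in\bE$ which are linearly independent over $\Q$.
\end{Corollary}

For the second theorem, fix $m,l\ge0$ and the following data.
\begin{itemize}
\item Numbers $\xi_1,\dots,\xi_m\in\bE$ such that $1,\xi_1,\dots,\xi_m$ are linearly independent over $\Q$.
\item Series $\varphi_1,\dots,\varphi_l\in\cF$, algebraically independent over $\Q(z)$, such that the vector $(1,\varphi_1,\dots,\varphi_l)$ satisfies a first order linear differential system over $\Q(z)$ with no pole at $z=1$. We put $\eta_k=\varphi_k(1)$.
\end{itemize}

\begin{Theorem}\label{GCD}
Let $x_n=(q_n,u_{n,1},\dots,u_{n,m},v_{n,1},\dots,v_{n,l})$, $n\ge1$, be integer points with $q_n\neq0$ and
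\begin{gather*}
n!\mid q_n,\qquad v_{n,k}\equiv\eta_k\pmod{n!},\\
|q_n|,\ |v_{n,k}|\le n!^{1+o(1)},\qquad |u_{n,j}-\xi_jq_n|\le n!^{o(1)}
\end{gather*}
for all $j$ and $k$. Let $f,g$ be non-zero integer polynomials in $1+m+l$ variables.
\begin{itemize}
\item[(a)] We have $f(x_n)\ne0$ for all large $n$.
\item[(b)] If $f$ and $g$ are coprime over $\Q$, then for every $\epsilon>0$ and all large $n$
\[
\gcd\big(f(x_n),g(x_n)\big)\le n!^{\epsilon}.
\]
\end{itemize}
\end{Theorem}

The main case is $q_n=n!$, $u_{n,j}=\lfloor n!\,\xi_j\rfloor$, with $v_{n,k}$ a partial sum of an Euler type series. The $\xi_j$ may be algebraically dependent.

\subsection{Comparisons to earlier results}

Chudnovsky \cite{Ch} announced a sharp linear independence measure for numbers of $\bE$, but his zero estimate had a gap; see the account in \cite{FR}. Zudilin \cite{Zu} proved that irrational numbers of $\bE$ have irrationality exponent $2$ under additional hypotheses, and Fischler and Rivoal \cite{FR} removed these. Their inequality is the case $m=1$, $\xi_0=1$ of \eqref{BAKER}, without the gain from factorials. The present state of the theory is reviewed in \cite{AF}. Euler type series have been studied separately, through global relations and lower bounds at some prime of a given range \cite{BCY,MZ}. Theorem \ref{SUB} treats both kinds of series in one inequality.

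In Schlickewei's theorem the set of primes is fixed, whereas in \eqref{SUBINEQ} it grows with $x$. For algebraic coefficients, even the special case $\|n!\sqrt2\|>n!^{-\epsilon}$ seems to be known only under the $abc$ conjecture. Here $\|\cdot\|$ is the distance to the nearest integer.

Theorem \ref{GCD} corresponds to the results of \cite{BCZ}, of Corvaja and Zannier \cite{CZ} and of Levin \cite{Le} on coprime polynomials at $S$-unit points. Those results apply to linear recurrences with constant coefficients, and do not cover the sequences considered here. For $A_n=n!\sum_{k\le n}1/k!$, Sondow and Schalm \cite{SS} bounded products of consecutive values of $\gcd(A_n,n!)$, which controls this gcd for most $n$; see also \cite{BKZ}. Theorem \ref{GCD} applies to every large $n$.

Our results have three limitations. First, we give no explicit constants, so the explicit error terms of \cite{Ma,ELM} are not superseded. Second, the points and the Taylor coefficients are rational, and we do not settle the conjecture that $e^{\sqrt2}$ has irrationality exponent $2$. Third, $|\cdot|_!$ does not detect high powers of a single prime.

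\subsection{Examples}

The details are in Section \ref{EXPROOFS}.

\begin{Example}\label{EX1}
Let $1,\xi_1,\dots,\xi_m\in\bE$ be linearly independent over $\Q$, for instance $\xi_j=e^j$. For all positive integers $n_j$ and all choices of signs,
\[
\|\pm n_1!\,\xi_1\pm\dots\pm n_m!\,\xi_m\|\ge c(\epsilon)\,n!^{-\epsilon},\qquad n=\max_jn_j .
\]
In particular $\|n!\,\xi\|=n!^{-o(1)}$ for every irrational $\xi\in\bE$. The irrationality exponent $2$ gives only the lower bound $n!^{-1-o(1)}$.
\end{Example}

\begin{Example}\label{EX2}
Let $\eta=\sum_{k\ge0}k!\in\Zh$. All but finitely many reduced fractions $p/q$ satisfy
\[
|qe-p|\cdot|q\eta-p|_!\cdot q^*>\max\{|p|,|q|\}^{-\epsilon}.
\]
\end{Example}

\begin{Example}\label{EX3}
Let
\[
D_n=n!\sum_{k=0}^n\frac{(-1)^k}{k!},\qquad A_n=n!\sum_{k=0}^n\frac1{k!},\qquad K_n=\sum_{k=0}^{n-1}k! .
\]
Coprime polynomials evaluated at $(n!,D_n,A_n,K_n)$ have gcd $n!^{o(1)}$. This applies to
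\[
\gcd(D_n,A_n),\quad \gcd(D_n,K_n),\quad\gcd(D_n,n!+1),\quad\gcd(A_n,n!),\quad\gcd(K_n,n!).
\]
(Kurepa's conjecture predicts that the last one equals $2$ for $n\ge2$.)
\end{Example}

\section{Proofs}

\subsection{Siegel's lemma and the two rings of series}\label{PRE}

Put $\K=\Q(z)$ and $\theta=z\,d/dz$. Let $\cO\subset\K$ be the ring of functions without a pole at $z=1$. We write $\ord$ for the order of a series in $\Q((z))$, and $\deg$ for the degree in $z$ of a series in $\Q((1/z))$.

We use Siegel's lemma in its classical form: a system of $M$ homogeneous linear equations in $N>M$ unknowns, with integer coefficients bounded by $A\ge1$, has a non-zero integer solution bounded by $(NA)^{M/(N-M)}$.

If $i+j\ge k$, we may choose $i'\le i$ and $j'\le j$ with $i'+j'=k$. Since $\binom{k}{i'}$ divides $d_k$, we have $k!\mid d_k\,i'!\,j'!$. It follows that products of series satisfying \eqref{FDEF} again satisfy it, with a larger $C$. Thus $\cF$ is a ring containing $\Z[1/z]$, and $\varphi\mapsto\varphi(1)$ is a ring homomorphism. In the same way, \eqref{FDEF} implies
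\begin{equation}\label{DIV}
k!\mid d_k^{\,C+1}\,i!\,c_j\qquad(i+j\ge k).
\end{equation}
Both $\cE$ and $\cF$ are stable under $\theta$.

Let $Q=\sum_{\nu=0}^Nq_\nu z^\nu/\nu!$. For $f=\sum a_kz^k/k!$ and $\varphi=\sum c_kz^{-k}$ we have
\begin{align}
Qf&=\sum_{t\ge0}\frac{z^t}{t!}\sum_{\nu\le\min(t,N)}q_\nu\binom t\nu a_{t-\nu},\label{PE}\\
N!\,z^{-N}Q\varphi&=\sum_{t\ge0}z^{-t}\sum_{i\le\min(t,N)}q_{N-i}\binom Ni\,i!\,c_{t-i}.\label{PF}
\end{align}

The next lemma is due to Andr\'e \cite{An}. We recall its deduction from the following theorem, which combines work of the Chudnovskys, Andr\'e and Katz (see \cite{An,DGS}): \emph{if $\sum a_kz^k/k!\in\cE$, then the minimal differential operator of the $G$-function $\sum a_kt^k$ has only regular singularities on the projective line.}

\begin{Lemma}\label{SYS}
Any finite subset of $\cE$, or of $\cF$, is contained among the entries of a vector $\mathbf f$ over the same ring such that $\theta\mathbf f=A\mathbf f$ for a matrix $A$ over $\Q[z,1/z]$.
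\end{Lemma}

\begin{proof}
Consider a non-zero series $\sum a_kz^k/k!\in\cE$ or $\sum a_kk!\,z^{-k}\in\cF$. In both cases $\sum a_kt^k$ is a $G$-function. Write its minimal operator as $\sum_{j=0}^dt^jp_j(\vartheta)$, where $\vartheta=t\,d/dt$ and $p_0p_d\ne0$. Regularity at $0$ and $\infty$ means that $\deg p_0=\deg p_d=\max_j\deg p_j$. The recurrence $\sum_jp_j(k-j)a_{k-j}=0$ shows that the operators
\[
\sum_{j=0}^dt^jp_j(\vartheta)\prod_{i=0}^{d-j-1}(\vartheta-i)\qquad\text{and}\qquad
\sum_{j=0}^dt^jp_j(\vartheta)\prod_{i=1}^{j}(\vartheta+i)
\]
annihilate $\sum a_kt^k/k!$ and $\sum a_kk!\,t^k$, respectively. In each of them the coefficient of the highest power of $\vartheta$ is a monomial in $t$. Taking $t=z$ or $t=1/z$, we get a monic equation in $\theta$ over $\Q[z,1/z]$. Now let $\mathbf f$ consist of the given series and sufficiently many of their $\theta$-derivatives.
\end{proof}

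\subsection{Construction of Hermite--Pad\'e type approximations}\label{PADE}

Let $V=\K^v$ carry an operator $\nabla=\theta+\Gamma$, where $\Gamma$ is a matrix over $\cO$. A $\K$-subspace $U$ is \emph{stable} if $\nabla U\subset U$. A \emph{block at $0$} is a matrix $F$ over $\cE$ with $v$ columns such that
\begin{equation}\label{BLOCK}
F\,\nabla P=\theta(FP)+\Gamma_FFP\qquad(P\in V)
\end{equation}
for some square matrix $\Gamma_F$ over $\K$. A \emph{block at $\infty$} is a matrix over $\cF$ with the same property.

Suppose that finitely many blocks are given, each with a non-negative integer weight. Every row receives the weight of its block. We write $\lambda$ for a row at $0$ and $a$ for its weight, and $\mu$ for a row at $\infty$ and $b$ for its weight. Let $c$ be a real number such that
\begin{equation}\label{TOTAL}
\text{the sum of the weights of all rows is less than }cv .
\end{equation}

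Let $U\subset V$ be a subspace. The rows at $0$ define $\K$-linear maps $U\to\Q((z))$. Let $\rho_0(U)$ be the largest total weight of a set of rows whose maps are linearly independent over $\Q((z))$. Define $\rho_\infty(U)$ in the same way, using the rows at $\infty$ and the field $\Q((1/z))$. Put $\rho=\rho_0+\rho_\infty$.

By \eqref{TOTAL} we have $\rho(V)<cv$. Fix a non-zero stable subspace $W$, of least dimension $w$, with
\begin{equation}\label{W}
\rho(W)<cw .
\end{equation}
This choice is modelled on the Harder--Narasimhan argument of Faltings and W\"ustholz \cite{FW}. Put $c_0=\rho(W)/w<c$.

Let $e_1,\dots,e_w\in\Z[z]^v$ be a basis of the $\Q[z]$-module $W\cap\Q[z]^v$, and let $s$ bound the degrees of their entries. They are also a basis of the $\cO$-module $W\cap\cO^v$, which $\nabla$ preserves. Hence the vectors $e_l(1)$ span
\[
W(1)=\{P(1):P\in W\cap\cO^v\}\subset\Q^v .
\]
Moreover, there is $\Delta\in\Z[z]$ with $\Delta(1)\ne0$ such that $D=\Delta\nabla$ preserves $\sum_l\Z[z]e_l$. By \emph{coordinates} on $W$ we mean those in the basis $(e_l)$.

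Let $0<\delta<\min\{1,c-c_0\}$ and $N=\lfloor(c_0+\delta)n\rfloor$. In this subsection and the next, the constants implied by $O$ do not depend on $n$, $k$ or $\delta$. The meaning of ``large $n$'' may depend on $\delta$.

\begin{Lemma}\label{EXIST}
For large $n$ there is a non-zero vector
\[
P=\sum_{l=1}^wQ_le_l,\qquad Q_l=\sum_{\nu=0}^Nq_{l,\nu}\frac{z^\nu}{\nu!},\qquad q_{l,\nu}\in\Z,\quad|q_{l,\nu}|\le n!^{\delta},
\]
such that, for all rows and all $k\ge0$,
\begin{equation}\label{ORD}
\ord\,\lambda D^kP\ge an-O(k+1),\qquad \deg\mu D^kP\le N-bn+O(k+1).
\end{equation}
The coordinates of $D^kP$ are polynomials of degree at most $N+O(k)$.
\end{Lemma}

\begin{proof}
Fix sets of rows $I_0$ and $I_\infty$ which realize $\rho_0(W)$ and $\rho_\infty(W)$. We require
\[
\ord\,\lambda P\ge an\quad(\lambda\in I_0),\qquad \deg\big(N!\,z^{-N-s}\mu P\big)\le-bn\quad(\mu\in I_\infty).
\]
Here $\lambda e_l\in\cE$ and $z^{-s}\mu e_l\in\cF$. So these are $c_0wn$ linear equations in more than $(c_0+\delta)wn$ unknowns $q_{l,\nu}$.

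By \eqref{PE}, each equation at $0$ can be written with integer coefficients of size $e^{O(n)}$. By \eqref{PF} and \eqref{DIV}, the same holds at $\infty$ once the equation for $z^{-t}$ is multiplied by $d_t^{\,C+1}/t!$. Siegel's lemma gives a non-zero solution of size $e^{O(n/\delta)}\le n!^\delta$.

Any other row at $0$, of weight $a>0$, is on $W$ a $\Q((z))$-linear combination of the rows of $I_0$ of weight at least $a$. Otherwise we could add it to $I_0$, or exchange it for a row of smaller weight, and increase the total weight. This combination does not depend on $n$. The same argument applies at $\infty$, and for rows of weight zero there is nothing to prove. This gives \eqref{ORD} for $k=0$.

By \eqref{BLOCK}, one application of $D$ lowers the least order within a block at $0$ by at most a constant, and raises the largest degree within a block at $\infty$ by at most a constant. This gives \eqref{ORD} for all $k$. The last assertion follows from the choice of $\Delta$.
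\end{proof}

Next we show that few derivatives are needed to span $W(1)$. The proof adapts Shidlovskii's lemma \cite[Chapter 3]{Sh}. For related zero estimates with obstructing subspaces, see \cite{FR}.

\begin{Lemma}\label{RANK}
For large $n$ the vectors $(D^kP)(1)$, $0\le k\le2w\delta n$, span $W(1)$.
\end{Lemma}

\begin{proof}
Let $U\subset W$ be the $\K$-span of all $D^kP$, and let $u=\dim U$. Then $U$ is stable, and
\[
\pi=P\wedge DP\wedge\dots\wedge D^{u-1}P\neq0 .
\]
Let $\nabla$ and $D$ act on $\bigwedge^uW$ by Leibniz's rule. Then $\K\pi$ is a stable line. Let $\Pi$ be a non-zero coordinate of $\pi$. It is a polynomial.

We claim the following. If $\ell:\bigwedge^uW\to\Q((z))$ is a fixed $\K$-linear map and $\ell(\pi)\ne0$, then
\begin{equation}\label{SHID}
\ord\,\ell(\pi)=\ord\,\Pi+O(1).
\end{equation}
Indeed, every stable line is isomorphic, as a differential module, to one of the finitely many Jordan--H\"older factors of $\bigwedge^uW$. The homomorphisms between two differential modules over $\K$ form a finite-dimensional $\Q$-space. Hence every stable line has a generator $\pi_0$ in one of finitely many fixed finite-dimensional $\Q$-subspaces of $\bigwedge^uW$. The non-zero members of a finite-dimensional $\Q$-space of Laurent series have only finitely many orders. So $\ell(\pi_0)$ and the non-zero coordinates of $\pi_0$ have bounded orders, and \eqref{SHID} follows. In the same way, $\deg\ell(\pi)=\deg\Pi+O(1)$ for a fixed map $\ell$ into $\Q((1/z))$ with $\ell(\pi)\ne0$.

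Take a set of rows realizing $\rho_0(U)$, and complete it by coordinate maps to $u$ maps which are independent on $U$. Their determinant is a map $\ell$ as above, drawn from a fixed finite list, and $\ell(\pi)\neq0$. By Lemma \ref{EXIST} and \eqref{SHID},
\[
\ord\,\Pi\ge\rho_0(U)n-O(1).
\]
The same argument at $\infty$ gives $\deg\Pi\le uN-\rho_\infty(U)n+O(1)$. Thus the order $\tau$ of $\Pi$ at $z=1$ satisfies
\[
0\le\tau\le\deg\Pi-\ord\,\Pi\le\big(u(c_0+\delta)-\rho(U)\big)n+O(1).
\]
If $U\ne W$, then $\rho(U)\ge cu$ by the minimality of $W$, and the right side is negative for large $n$. Therefore $U=W$ and $\tau\le w\delta n+O(1)$.

Now $\bigwedge^wW$ has dimension one, and $D$ acts on its coordinate as $\Delta\theta$ plus multiplication by a polynomial. Since $\Delta(1)\ne0$, the coordinate of $D^\tau\pi$ is non-zero at $z=1$. But $D^\tau\pi$ is a sum of wedge products of vectors $D^kP$ with $k<\tau+w$. Hence the coordinate vectors of these have rank $w$ at $z=1$. Finally, $\tau+w\le2w\delta n$ for large $n$.
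\end{proof}

\subsection{Numerical linear forms}

\begin{Lemma}\label{NUM}
For every large $n$, the space $W(1)$ is spanned by vectors $y\in\Z^v$ such that, for all rows,
\[
|y|\le n!^{c},\qquad|\lambda(1)y|\le n!^{c-a},\qquad n!^{b}\mid\mu(1)y .
\]
\end{Lemma}

\begin{proof}
Let $k\le2w\delta n$. Multiplication by $z$ and the operator $\theta$ send $\sum q_\nu z^\nu/\nu!$ to $\sum\nu q_{\nu-1}z^\nu/\nu!$ and $\sum\nu q_\nu z^\nu/\nu!$. Hence the coordinates of $D^kP$ have the form $\sum q_\nu z^\nu/\nu!$ with
\[
q_\nu\in\Z,\qquad|q_\nu|\le n!^\delta n^{O(k)}\le n!^{O(\delta)}.
\]
By Lemma \ref{EXIST} there is an integer $N'=N+O(\delta n)$ which bounds their degrees and satisfies $\deg\mu D^kP\le N'-bn$ for all rows at $\infty$. Let $B$ bound the weights, and let $C$ be valid in \eqref{FDEF} for all the series $z^{-s}\mu e_l$. Put
\[
y=d_{Bn}^{\,C+1}\,N'!\,(D^kP)(1)\in\Z^v .
\]
These vectors span $W(1)$ by Lemma \ref{RANK}, and $|y|\le n!^{c_0+O(\delta)}$.

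By \eqref{PE} and \eqref{ORD}, the coefficient of $z^t$ in $\lambda D^kP$ is at most $n!^{O(\delta)}e^{O(t)}/t!$ in absolute value, and it vanishes for $t<an-O(\delta n)$. Summing over $t$ gives $|\lambda(1)y|\le n!^{c_0-a+O(\delta)}$.

The number $\mu(1)y$ is the sum in $\Zh$ of the coefficients of
\[
d_{Bn}^{\,C+1}\,N'!\,z^{-N'-s}\mu D^kP .
\]
Only powers $z^{-t}$ with $t\ge bn$ occur here. By \eqref{PF} and \eqref{DIV}, each of their coefficients is divisible by $(bn)!$, and hence by $n!^b$.

It remains to choose $\delta$ so small that the terms $O(\delta)$ are less than $c-c_0$.
\end{proof}

\subsection{A box principle with a fixed span}

We now remove the differential structure from the statement. Under the hypothesis of the next theorem, Dirichlet's box principle gives a non-zero solution of \eqref{BOXINEQ} for arbitrary vectors over $\R$ and $\Zh$. The point of the theorem is that $T$ does not depend on $n$.

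\begin{Theorem}\label{BOX}
Let finitely many vectors $\lambda_i\in\bE^r$ and $\mu_j\in\bF^r$ be given, together with integers $a_i,b_j\ge0$ and a real number $c$ such that
\[
\sum_ia_i+\sum_jb_j<rc .
\]
Then there is a non-zero subspace $T\subset\Q^r$ which, for every large $n$, is spanned by vectors $y\in\Z^r$ satisfying, for all $i$ and $j$,
\begin{equation}\label{BOXINEQ}
|y|\le n!^c,\qquad|y\cdot\lambda_i|\le n!^{c-a_i},\qquad n!^{b_j}\mid y\cdot\mu_j .
\end{equation}
\end{Theorem}

\begin{proof}
We enlarge the ring of coefficients, in the spirit of Chudnovsky's graded Pad\'e approximations \cite{Ch}. By Lemma \ref{SYS} there are a vector $\mathbf f$ over $\cE$, a vector $\boldsymbol\varphi$ over $\cF$ and constant integer matrices $\Lambda_i,\Lambda_j'$ such that
\[
\theta\mathbf f=A\mathbf f,\qquad\theta\boldsymbol\varphi=A'\boldsymbol\varphi,\qquad
\lambda_i=\Lambda_i\mathbf f(1),\qquad\mu_j=\Lambda_j'\boldsymbol\varphi(1),
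\]
with $A,A'$ over $\Q[z,1/z]$. Define square matrices $G,G'$ over $\Q[[z-1]]$ by
\[
\theta G=-GA,\qquad\theta G'=-G'A',\qquad G(1)=I,\qquad G'(1)=I .
\]

Let $R_N\subset\Q[[z-1]]$ be the $\cO$-module generated by the monomials of degree at most $N$ in the entries of $G$ and $G'$. It is free and stable under $\theta$. Its rank $h(N)\ge1$ grows at most polynomially, so $\liminf h(N+1)/h(N)=1$. We may therefore fix $N$ and $c'<c$ with
\begin{equation}\label{FOLNER}
h(N+1)\Big(\sum a_i+\sum b_j\Big)<c'\,r\,h(N).
\end{equation}
Let $V=(\K R_N)^r$ and $v=rh(N)$. An $\cO$-basis $E_1,\dots,E_v$ of $R_N^r$ identifies $V$ with $\K^v$, and $\theta$ with an operator $\nabla$ as in Section \ref{PADE}.

Let $\psi$ be a row vector whose entries are an $\cO$-basis of $R_{N+1}$. Write $\theta\psi=\psi\Gamma'$. For $P\in V$, viewed as a column of $r$ series, there is a unique matrix $S_i(P)$ over $\K$ with
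\begin{equation}\label{S}
P^T\Lambda_iG=\psi\,S_i(P).
\end{equation}
Define a matrix $F_i$, with $h(N+1)$ rows and $v$ columns, by $F_iP=S_i(P)\mathbf f$. Differentiating \eqref{S} gives
\[
S_i(\theta P)=\theta S_i(P)+\Gamma'S_i(P)+S_i(P)A .
\]
Multiplying on the right by $\mathbf f$, we see that $F_i$ satisfies \eqref{BLOCK}.

If $P\in R_N^r$, then $S_i(P)$ has entries in $\cO$. Setting $z=1$ in \eqref{S} and multiplying by $\mathbf f(1)$, we obtain
\begin{equation}\label{EVAL}
P(1)\cdot\lambda_i=\psi(1)\,(F_iP)(1),
\end{equation}
where $P(1)\in\Q^r$ is the value of the column of series.

Now multiply $F_i$ by a suitable polynomial which does not vanish at $1$. Its entries then lie in $\cE$, and a relation \eqref{BLOCK} still holds. So we have a block at $0$, to which we give the weight $a_i$. In the same way $\Lambda_j'$, $G'$ and $\boldsymbol\varphi$ produce a block $F_j'$ at $\infty$ of weight $b_j$; here we also multiply by a power of $1/z$. By \eqref{FOLNER}, condition \eqref{TOTAL} holds with $c'$. Let $W$ be the corresponding subspace \eqref{W}.

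Define $\iota:\Q^v\to\Q^r$ by $\iota(y)=\sum_ly_lE_l(1)$, and put $T=\iota(W(1))$. Then $T$ consists of the values at $1$ of the columns of series in $W\cap R_N^r$. This module is non-zero and stable under $\theta$. A non-zero power series in $z-1$ has some iterated $\theta$-derivative which does not vanish at $1$. Hence $T\ne0$.

Apply \eqref{EVAL} to $P=\sum y_lE_l$. It shows that $\iota(y)\cdot\lambda_i$ is a fixed rational linear combination of the entries of $F_i(1)y$. Likewise $\iota(y)\cdot\mu_j$ is a fixed rational linear combination of the entries of $F_j'(1)y$. Let $q$ be a common denominator of these combinations and of $\iota$. If $y$ runs through the vectors of Lemma \ref{NUM}, then the vectors $q\,\iota(y)$ span $T$. They satisfy \eqref{BOXINEQ} for large $n$, because $c'<c$.
\end{proof}

\subsection{Proof of Theorem \ref{SUB} and its corollary}

We begin with a parametric form of the theorem.

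\begin{Lemma}\label{PAR}
Let $L_i,M_i$ be as in Theorem \ref{SUB}, with $r\ge1$. Let $\ell_i$ and $m_i\ge0$ be integers with $\sum\ell_i<\sum m_i$. Then there is a proper subspace of $\Q^r$ which, for every large $n$, contains all $x\in\Z^r$ with
\[
|L_i(x)|\le n!^{\ell_i+1/(3r)},\qquad n!^{m_i}\mid M_i(x)\qquad(i=1,\dots,r).
\]
\end{Lemma}

\begin{proof}
Let $L,M$ be the coefficient matrices, and let $\lambda_i,\mu_i$ be the columns of their adjugates. Then
\begin{equation}\label{ADJ}
(\det L)\,y\cdot x=\sum_i(y\cdot\lambda_i)L_i(x),\qquad(\det M)\,y\cdot x=\sum_i(y\cdot\mu_i)M_i(x).
\end{equation}
Choose an integer $s\ge\max_i\{1,-\ell_i,m_i\}$. Theorem \ref{BOX} applies with
\[
a_i=s+\ell_i,\qquad b_i=s-m_i,\qquad c=2s-\frac1{2r},
\]
since $\sum a_i+\sum b_i\le2rs-1<rc$.

Let $y$ satisfy \eqref{BOXINEQ}. The first identity in \eqref{ADJ} gives $|y\cdot x|=O(n!^{s-1/(6r)})$. The second shows that $y\cdot x$ is divisible by
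\[
\frac{n!^s}{\gcd(\det M,n!^s)}\ge\frac{n!^s}{\gcd(\det M,n!)^s}=n!^{s-o(1)}.
\]
So $y\cdot x=0$ for large $n$. Hence $x$ is orthogonal to $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SUB}]
Fix an integer $K>(2r+1)/\epsilon$, and put $B=r(K+1)+1$. Since $r\ge2$, we may ignore finitely many solutions. Given a large solution $x$, define $n$ by $n!^K\le|x|<(n+1)!^K$. Let $\ell_i$ be the least integer $\ge-B$ with $|L_i(x)|\le n!^{\ell_i}$. Then $\ell_i\le K+1$. Let $m_i$ be the largest integer in $[0,B]$ with $(m_in)!\mid M_i(x)$. Then $n!^{m_i}\mid M_i(x)$.

We claim that $\sum\ell_i<\sum m_i$. This is clear if some $\ell_i=-B$ or some $m_i=B$. Otherwise $|L_i(x)|>n!^{\ell_i-1}$ and $|M_i(x)|_!\ge n!^{-m_i-1-o(1)}$ for all $i$, and \eqref{SUBINEQ} gives
\[
\sum\ell_i-\sum m_i\le2r-K\epsilon+o(1)<0 .
\]
There are finitely many possible tuples $(\ell_i,m_i)_i$, and Lemma \ref{PAR} applies to each of them.
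\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
We may suppose that $\epsilon<1$. We use induction on $m$, the case $m=0$ being trivial. Write $\Lambda=\sum\beta_j\xi_j$, and consider the vectors with $|\Lambda|\,\beta_0^*\cdots\beta_m^*\le H^{1-\epsilon}$.

If no $\beta_j$ vanishes and $H=|\beta_k|$, such a vector satisfies \eqref{SUBINEQ} with $L_k=\Lambda$, $L_j=\beta_j$ for $j\ne k$, and $M_j=\beta_j$ for all $j$. So all the vectors under consideration lie in finitely many rational hyperplanes.

On such a hyperplane one coordinate, say $\beta_m$, equals $\sum_{j<m}t_j\beta_j$ with fixed $t_j\in\Q$. Then $\Lambda=\sum_{j<m}\beta_j(\xi_j+t_j\xi_m)$ and $H=O(\max_{j<m}|\beta_j|)$. The numbers $\xi_j+t_j\xi_m\in\bE$ are linearly independent over $\Q$, and $\beta_m^*\ge1$. The induction hypothesis now gives \eqref{BAKER}.
\end{proof}

\subsection{Proof of Theorem \ref{GCD}}

We first show that the $\eta_k$ are algebraically independent in a strong sense. This is the Siegel--Shidlovskii argument for Euler type series, as in \cite{BCY}.

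\begin{Lemma}\label{ND}
If $\Phi\in\Z[Y_1,\dots,Y_l]$ is non-zero, then $\Phi(\eta_1,\dots,\eta_l)$ is non-degenerate.
\end{Lemma}

\begin{proof}
We may suppose that $l\ge1$. Let $V$ be the space of polynomials in $\K[Y_1,\dots,Y_l]$ of degree at most $N$, where $N>\deg\Phi$. Use the monomial basis, and let $v=\dim V$. The differential system defines an operator $\nabla$ as in Section \ref{PADE}, with $(\nabla P)(\varphi_1,\dots,\varphi_l)=\theta\big(P(\varphi_1,\dots,\varphi_l)\big)$. So the row of monomials in the $\varphi_k$ is a block at $\infty$. Give it the weight $1$, and take $c=1/(v-1)$.

By algebraic independence this row is non-zero on every non-zero subspace of $V$. Hence $\rho(W)=1$, and \eqref{W} forces $W=V$. Lemma \ref{NUM} now yields $v$ linearly independent integer polynomials $P$, with coefficients at most $n!^{1/(v-1)}$ in absolute value and with $n!\mid P(\eta)$.

The products of $\Phi$ with monomials give $v-O(v/N)$ independent members of $V$. Complete them to a basis by some of the polynomials $P$. The coefficient matrix of this basis has a non-zero integer determinant, of size at most $n!^{O(1/N)}$ for large $n$. Modulo $\gcd(\Phi(\eta),n!)$, the matrix annihilates the vector of monomials in the $\eta_k$, one of whose entries is $1$. So this gcd divides the determinant. As $N$ is arbitrary, the lemma follows.
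\end{proof}

In particular $\Z[\eta]=\Z[\eta_1,\dots,\eta_l]$ is a polynomial ring. Denote the variables of Theorem \ref{GCD} by $X_0,\dots,X_m,Y_1,\dots,Y_l$. Let $\cP_N$ be the space of rational polynomials of degree at most $N$ in them, and let $R=\dim\cP_N$. For a multi-index $\kappa=(i,\sigma,\tau)$ of total degree at most $N$, put
\[
L^\kappa=X_0^i\prod_j(X_j-\xi_jX_0)^{\sigma_j}\prod_kY_k^{\tau_k},\qquad
M^\kappa=X_0^i\prod_jX_j^{\sigma_j}\prod_k(Y_k-\eta_k)^{\tau_k},
\]
and define its weight by $\omega(\kappa)=i+\sum_k\tau_k$. These are bases of the polynomials of degree at most $N$ over $\Z[\xi]$ and over $\Z[\eta]$, respectively. The hypotheses on $x_n$ give
\begin{equation}\label{NEUTRAL}
|L^\kappa(x_n)|\le n!^{\omega(\kappa)+o(1)},\qquad n!^{\omega(\kappa)}\mid M^\kappa(x_n).
\end{equation}

\begin{proof}[Proof of part (a)]
Suppose that $f(x_n)=0$ for infinitely many $n$. Among the infinite sets of such $n$, choose one, $\mathcal N$, for which the ideal of rational polynomials vanishing at all $x_n$, $n\in\mathcal N$, is maximal under inclusion. A polynomial outside this ideal then vanishes at $x_n$ for only finitely many $n\in\mathcal N$. Fix $N\ge\deg f$, and let $I\ne0$ be the intersection of the ideal with $\cP_N$. Put $r=\dim\cP_N/I\ge1$.

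Choose real numbers $t_1,\dots,t_l$ which are algebraically independent over $\Q(\xi_1,\dots,\xi_m)$, and embed $\Z[\eta]$ in $\R$ by $\eta_k\mapsto t_k$. In $\cP_N\otimes\R$, let $\mathcal A_h$ be the span of the $L^\kappa$ of weight less than $h$, and let $\mathcal B_h$ be the span of the $M^\kappa$ of weight at least $h$. Neither span changes if we use instead the polynomials
\[
Z^\kappa=X_0^i\prod_j(X_j-\xi_jX_0)^{\sigma_j}\prod_k(Y_k-t_k)^{\tau_k}.
\]
Indeed, shifting $Y_k$ by a constant adds terms of lower weight, and shifting $X_j$ by a multiple of $X_0$ adds terms of higher weight. Hence $\cP_N\otimes\R=\mathcal A_h\oplus\mathcal B_h$. Denoting images modulo $I\otimes\R$ by a bar, we get
\begin{equation}\label{DIM}
r-\dim\overline{\mathcal A}_h\le\dim\overline{\mathcal B}_h\qquad(h=1,\dots,N).
\end{equation}

Select a basis of the quotient from the $L^\kappa$, greedily in order of increasing weight. Select another from the $M^\kappa$, greedily in order of decreasing weight. Their total weights are the sums over $h$ of the left and right sides of \eqref{DIM}, respectively.

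Express both bases in a basis of $\cP_N/I$ made of monomials, and let $\tilde x_n\in\Z^r$ be the vector of values of these monomials at $x_n$. After clearing denominators, we obtain $r$ linear forms over $\Z[\xi]$ and $r$ linear forms over $\Z[\eta]$. Both determinants are non-zero, and the second is non-degenerate by Lemma \ref{ND}. For $n\in\mathcal N$, the values of the forms at $\tilde x_n$ obey \eqref{NEUTRAL}.

If one of the inequalities \eqref{DIM} were strict, Lemma \ref{PAR} would put $\tilde x_n$ in a fixed proper subspace for all large $n\in\mathcal N$. This contradicts the choice of $\mathcal N$. So equality holds throughout, and $I\otimes\R$ is the direct sum of its intersections with $\mathcal A_h$ and $\mathcal B_h$, for every $h$. Thus $I\otimes\R$ is graded by the weight in the basis $Z^\kappa$. It is therefore stable under the operator $Z^\kappa\mapsto\omega(\kappa)Z^\kappa$, which is
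\[
X_0\frac{\partial}{\partial X_0}+\sum_kY_k\frac{\partial}{\partial Y_k}
+\sum_{j=1}^m\xi_jX_0\frac{\partial}{\partial X_j}-\sum_kt_k\frac{\partial}{\partial Y_k}.
\]
The numbers $1,\xi_1,\dots,\xi_m,t_1,\dots,t_l$ are linearly independent over $\Q$. So the rational space $I$ is stable under each $X_0\,\partial/\partial X_j$, $j\ge1$, and each $\partial/\partial Y_k$. Applying these operators repeatedly to $f$, we reach a non-zero member of $I$ which involves only $X_0$. This is impossible, since $|q_n|\ge n!$.
\end{proof}

The proof of part (b) uses the small codimension of the ideal $(f,g)$, an idea taken from \cite{BCZ,CZ,Le}. The primes dividing $n!$ need a separate step.

\begin{proof}[Proof of part (b)]
We apply Theorem \ref{BOX} twice. Each time the unknown $y$ is the coordinate vector of a polynomial $P$, in a fixed basis of a subspace of $\cP_N$ consisting of integer polynomials. We take $c=N+\epsilon$. The real forms $y\cdot\lambda_\kappa$ are the coefficients of $P$ in the basis $L^\kappa$, with $a_\kappa=\omega(\kappa)$. By \eqref{NEUTRAL}, every solution of \eqref{BOXINEQ} then satisfies
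\begin{equation}\label{SMALL}
|P(x_n)|\le n!^{N+\epsilon+o(1)}.
\end{equation}
The solutions span a fixed non-zero space of polynomials. So, by part (a), for every large $n$ one of them has $P(x_n)\ne0$.

\emph{Step 1: the primes dividing $n!$.} Since $f$ and $g$ are coprime, we may suppose that $X_0\nmid f$. We show that
\begin{equation}\label{SMOOTH}
G_n':=\gcd(f(x_n),n!)=n!^{o(1)}.
\end{equation}
The polynomial $f_0=f(0,X_1,\dots,X_m,\eta_1,\dots,\eta_l)$ over $\Z[\eta]$ is non-zero, and $f_0(x_n)\equiv f(x_n)$ modulo $n!$. Thus $G_n'\mid f_0(x_n)$. Let $\gamma X^\nu$ be the leading term of $f_0$ in the graded lexicographic order. Put
\[
(J_\kappa,b_\kappa)=
\begin{cases}
\big(M^\kappa f_0/X^\nu,\ N-\omega(\kappa)\big)&\text{if }X^\nu\mid M^\kappa,\\
\big(M^\kappa,\ N-\omega(\kappa)+1\big)&\text{otherwise.}
\end{cases}
\]
By \eqref{NEUTRAL}, $n!^{b_\kappa}J_\kappa(x_n)$ is divisible by $n!^NG_n'$ in both cases.

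The transition matrix from the $M^\kappa$ to the $J_\kappa$ is triangular, with diagonal entries $\gamma$ or $1$. Hence, for $P\in\cP_N$ with coefficient vector $y$,
\[
\gamma^RP=\sum_\kappa(y\cdot\mu_\kappa)J_\kappa,\qquad\mu_\kappa\in\Z[\eta]^R .
\]
The second case occurs for $O(R/N)$ indices. So $\sum a_\kappa+\sum b_\kappa=RN+O(R/N)<Rc$ if $N$ is large, and Theorem \ref{BOX} applies to $\cP_N$.

Each solution satisfies $n!^NG_n'\mid\gamma^RP(x_n)$. The modulus divides $n!^{N+1}$, and $\gamma^R$ is non-degenerate by Lemma \ref{ND}. Hence $|P(x_n)|\ge n!^{N-o(1)}G_n'$ whenever $P(x_n)\ne0$. Together with \eqref{SMALL} this gives $G_n'\le n!^{\epsilon+o(1)}$. As $\epsilon$ is arbitrary, \eqref{SMOOTH} follows.

\emph{Step 2: the whole gcd.} Put $G_n=\gcd(f(x_n),g(x_n))$ and
\[
\mathcal J=f\,\cP_{N-\deg f}+g\,\cP_{N-\deg g}.
\]
By coprimality the two summands meet in $fg\,\cP_{N-\deg f-\deg g}$. So, for large $N$, the codimension of $\mathcal J$ in $\cP_N$ is a second difference of the polynomial $N\mapsto\dim\cP_N$. Thus $\dim\mathcal J=R-O(R/N^2)$.

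Choose a basis of $\mathcal J$ among the products of $f$ or $g$ with monomials. Then $G_n\mid P(x_n)$ for every $P$ with integer coordinates in this basis. Let the $y\cdot\mu_\kappa$ be the coefficients of $P$ in the basis $M^\kappa$, with $b_\kappa=N-\omega(\kappa)$. For large $N$,
\[
\sum a_\kappa+\sum b_\kappa=RN<(N+\epsilon)\dim\mathcal J,
\]
so Theorem \ref{BOX} applies to $\mathcal J$. For each solution, $P(x_n)$ is divisible by both $G_n$ and $n!^N$. Taking one with $P(x_n)\ne0$, we get from \eqref{SMALL} and \eqref{SMOOTH} that
\[
G_n\le n!^{\epsilon+o(1)}\gcd(G_n,n!^N)\le n!^{\epsilon+o(1)}(G_n')^N=n!^{\epsilon+o(1)}.
\]
Since $\epsilon$ is arbitrary, this proves part (b).
\end{proof}

\subsection{Proofs of the examples}\label{EXPROOFS}

For Example \ref{EX1}, apply Corollary \ref{COR} with $\xi_0=1$, $\beta_j=\pm n_j!$ for $j\ge1$, and $-\beta_0$ the integer nearest to $\sum_{j\ge1}\beta_j\xi_j$. Then $\beta_j^*=1$ for $j\ge1$, and $\beta_0^*\le H=O(n!)$.

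For Example \ref{EX2}, apply Theorem \ref{SUB} with $L_1=qe-p$, $M_1=q\eta-p$ and $L_2=M_2=q$. Both determinants are $\pm1$, and a line in $\Q^2$ contains at most one pair $(p,q)$ representing a reduced fraction.

For Example \ref{EX3}, take $\xi_1=e^{-1}$, $\xi_2=e$ and $\varphi_1=\sum k!\,z^{-k}$. This series satisfies $\theta\varphi_1=(1-z)\varphi_1+z$. It is transcendental over $\Q(z)$, because algebraic series in $1/z$ converge near $\infty$. Moreover
\[
|D_n-n!/e|\le1,\qquad|A_n-n!\,e|\le1,\qquad K_n\le n!,\qquad K_n\equiv\varphi_1(1)\pmod{n!}.
\]
So Theorem \ref{GCD} applies to $x_n=(n!,D_n,A_n,K_n)$.

\end{document}
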